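\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Xh}{\mathcal{X}}
\newcommand{\Ph}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\DA}{\mathbf{DA}}
\newcommand{\DAab}{\mathbf{DA}^{\mathrm{ab}}}
\newcommand{\HM}{H_{\mathcal{M}}}
\newcommand{\HO}{H_{\mathcal{M}/\mathcal{O}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\nr}{\mathrm{nr}}
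\newcommand{\cris}{\mathrm{cris}}
\newcommand{\pst}{\mathrm{pst}}
\newcommand{\isom}{\cong}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\newtheorem{ex}[defn]{Example}
\newtheorem{rem}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{conj}[defn]{Conjecture}

\begin{document}
\title[Integral and finite motivic cohomology]{Integral and finite motivic cohomology for motives of abelian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Beilinson's integral part of motivic cohomology equals the finite
part of Bloch and Kato for all motives of abelian type, and in weights at most
two for all smooth projective varieties. This holds for every prime $\ell$ and
at every finite place, including those above $\ell$. We also prove Fontaine's
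conjecture on independence of $\ell$ for mixed motives of abelian type.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The conjectures of Beilinson and of Bloch and Kato describe the same special
values of $L$-functions, but they do so in terms of different groups. The motivic
cohomology of a variety over a number field is too large for either purpose:
already for a point one has to pass from the multiplicative group to the units.
Beilinson \cite{Be} keeps the \emph{integral} classes, those which extend to a
regular proper model. Bloch and Kato \cite{BK} keep the \emph{finite} classes,
those whose $\ell$-adic regulator is unramified at the places prime to $\ell$ and
crystalline at the places above $\ell$. The two subspaces are conjectured to
agree, and the condition of Bloch and Kato at a given place is conjectured to be
independent of $\ell$. See \cite[Conjecture 1.2]{Sc2}.

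Scholl \cite{Sc2} proved the comparison for submotives of a product of $d$ curves
in weights $n\geq d$. Jannsen showed that it follows in general from the
conjectures of Tate and Parshin together with the monodromy-weight conjecture.
Both results leave out the places above $\ell$. At these places the comparison
has been studied mainly for good reduction, see \cite{Ni} and \cite{LS}.

In this paper we prove the conjecture in all weights for motives of abelian type,
in particular for all abelian varieties and all products of curves. We also prove
it in weights $n\leq 2$ for every smooth projective variety. The places above
$\ell$ are included, and nothing is assumed about the reduction. Thus an element
in the higher $K$-theory of an abelian variety is integral if and only if, for
one prime $\ell$, its regulator lies in the Bloch--Kato Selmer group. The same
method shows that the Weil--Deligne representations of a \emph{mixed} motive of
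abelian type are independent of $\ell$, including $\ell=p$, as conjectured by
Fontaine \cite[\S 2.4]{Fo}.\\

Let us describe the argument. The question is local, so let $K$ be a $p$-adic
field with residue field $k$, and let $j$ and $\iota$ be the inclusions of the
generic and the closed point of $\Spec\Oh_K$. A class in motivic cohomology is a
morphism of motives $x:\one\to T$ over $K$. It has a specialization
\[
 \spe(x):\one\to \iota^*j_*T,
\]
which is a morphism of motives over $k$. If $\spe(x)=0$, then $x$ is integral.
The central point of the paper is the equivalence
\[
 \reg_\ell(x)\in H^1_f\iff
 \text{the realization of $\spe(x)$ is zero},
\]
where the realization is $\ell$-adic cohomology for $\ell\neq p$ and rigid
cohomology for $\ell=p$. So all the conditions of Bloch and Kato are realizations
of one condition with rational coefficients. If $T$ is of abelian type, then so
is $\iota^*j_*T$. In a motive of abelian type over $k$, only the generalized
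eigenspace of Frobenius for the eigenvalue $1$ receives morphisms from $\one$.
By the Tate conjecture this eigenspace is a sum of shifts of $\one$, so every
realization detects $\spe(x)$.

Two recent developments make this possible. The first is the description of
Hyodo--Kato cohomology by a motivic monodromy operator, due to Binda, Gallauer and
Vezzani \cite{BGV} and based on \cite{AGV}. It lets us treat $\ell=p$ like any
other prime. The second is the Tate conjecture for abelian varieties over finite
fields. Milne \cite{Mi1} reduced it to the Hodge conjecture for abelian varieties
with complex multiplication, which is proved in the 2026 preprint \cite{OAI}; see
also the report \cite{Mi2}. We quote this theorem and use it once, in Section
\ref{sec:proof}. The results in weights $n\leq2$ do not depend on it.

We do not prove the conjecture for arbitrary varieties in weights $n\geq3$. There
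we only reduce it to the conjectures of Beilinson and Parshin over finite fields.
We also bound the quotient of motivic cohomology by its integral part only from
above.

\subsection*{Organization of the paper}
Section \ref{sec:setting} fixes the notation and states the conjecture. In
Section \ref{sec:sp} we relate the specialization map first to integrality and
then to the regulator. Section \ref{sec:ab} introduces motives with abelian
reduction.

The main results are stated and proved in Section \ref{sec:main}, and compared
with the literature in Section \ref{sec:comparison}. The proof of the structure
theorem over finite fields is postponed to Section \ref{sec:proof}.

An appendix recalls how the finite part is read off from the monodromy operator.

\section{Setting and preliminaries}\label{sec:setting}

\subsection{Arithmetic situation}
Throughout, $F$ is a number field and $K$ is a finite extension of $\Q_p$, with
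ring of integers $\Oh$ and residue field $k$ of order $q$. We write $G_K$, $W_K$
and $I_K$ for the absolute Galois group, the Weil group and the inertia group, and
\[
 \Spec K\xrightarrow{\ j\ }\Spec\Oh\xleftarrow{\ \iota\ }\Spec k
\]
for the two immersions. The letter $\ell$ denotes any prime, possibly $p$.

A \emph{good model} is a regular scheme $\Xh$, projective and flat over $\Oh$,
whose reduced special fibre $Y$ is a strict normal crossings divisor. For $a\geq1$
let $Y^{(a)}$ be the disjoint union of the intersections of $a$ distinct
components of $Y$. It is smooth and projective over $k$. By de Jong \cite{dJ},
every smooth projective $K$-scheme has an alteration which is the generic fibre
of a good model. We never require schemes to be geometrically connected.

\subsection{Motivic setting}
Let $\DA(S)$ be the stable $\infty$-category of \emph{compact} \'etale motives
over $S$ with rational coefficients, with unit object $\one$. We use the six
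functors, localization and absolute purity, as well as the formula
\[
 \Hom_{\DA(S)}(\one,\one(n)[i])=K_{2n-i}(S)^{(n)}_\Q
\]
for regular $S$; see \cite[\S\S 14--16]{CD}. For a scheme $f:X\to\Spec E$ over a
field we put $h(X)=f_*\one$. By a \emph{Chow motive} we mean a direct summand $M$
of $h(X)$ with $X$ smooth and projective. Its motivic cohomology is
\[
 \HM^i(M,n)=\Hom(\one,M(n)[i]).
\]
Every Chow motive over $K$ is a direct summand of the motive of the generic fibre
of a good model.

\begin{defn}
For a perfect field $E$ let $\DAab(E)\subset\DA(E)$ be the thick subcategory
generated by the motives $h(Z)(r)$, where $r\in\Z$ and $Z$ is a product of smooth
projective curves over $E$. Its objects are called \emph{of abelian type}.
\end{defn}

These categories are stable under tensor products and under inverse and direct
images along finite field extensions. Hence one can test over a finite extension
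whether a motive is of abelian type. The motive of an abelian variety is of
abelian type, since over a finite extension the variety is dominated by a product
of curves.

\subsection{Realizations}\label{sec:real}
A motive $M\in\DA(K)$ has a covariant $\ell$-adic realization $M_\ell$. Its
cohomology groups $H^a(M_\ell)$ are potentially semistable representations of
$G_K$. For $\ell\neq p$ this is no condition, and for $\ell=p$ it is proved in
\cite[\S 4]{DN}. Put
\[
 \Lambda_\ell=\Ql\quad(\ell\neq p),\qquad \Lambda_p=\Q_p^{\nr}.
\]
A potentially semistable representation $V$ has a Weil--Deligne representation
$W(V)$ over $\Lambda_\ell$, and the functor $W$ is exact \cite{Fo}. The
underlying space is $V$ for $\ell\neq p$ and $D_{\pst}(V)$ for $\ell=p$.

Over the residue field we use the covariant, exact and symmetric monoidal functors
\[
 \omega_\ell:\DA(k)\to D^b(\Lambda_\ell)
\]
given by geometric $\ell$-adic cohomology for $\ell\neq p$ \cite{Ay} and by rigid
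cohomology, with scalars extended to $\Lambda_p$, for $\ell=p$
\cite[\S 4]{BGV}. We abbreviate $H^a_\ell(P)=H^a(\omega_\ell P)$. These spaces
carry a functorial $\Lambda_\ell$-linear Frobenius $\varphi$. For $Z$ smooth and
projective, $H^a_\ell(h(Z)(r))$ is the $\ell$-adic or crystalline cohomology of
$Z$, and $\varphi=q^{-r}\mathrm{Fr}_Z^*$, where $\mathrm{Fr}_Z$ is the
$q$-Frobenius endomorphism. By \cite{De} and \cite{KM} this space is pure of
weight $a-2r$. This means that the eigenvalues of $\varphi$ are algebraic, with
all complex absolute values equal to $q^{(a-2r)/2}$.

\begin{defn}
A motive $P\in\DA(k)$ is \emph{detected} if for every $\ell$ the class map
\[
 \cl_\ell:\Hom(\one,P)\otimes_\Q\Lambda_\ell\to H^0_\ell(P)
\]
is injective.
\end{defn}
Note that the image of $\cl_\ell$ is always fixed by $\varphi$.

\subsection{Integral and finite classes}\label{sec:conj}
Let $M$ be a Chow motive over $K$ or $F$. From now on we assume
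\[
 i<2n,
\]
so that we are dealing with higher $K$-groups. Scholl has defined a subspace
$\HO^i(M,n)\subset\HM^i(M,n)$ of \emph{integral} classes. It has the following
properties, see \cite[\S 1]{Sc1} and \cite[\S\S 1--2]{Sc2}.
\begin{enumerate}
\item[(I1)] It is functorial in $M$. If $X$ has a regular proper flat model
$\Xh$, then $\HO^i(h(X),n)$ is the image of $K_{2n-i}(\Xh)^{(n)}_\Q$.
\item[(I2)] A class is integral if and only if it becomes integral over a finite
extension.
\item[(I3)] A class over $F$ is integral over the completion $F_v$ for almost all
finite places $v$. It is integral if and only if it is integral over every $F_v$.
\end{enumerate}

Put $T=M(n)[i]$ and $V_\ell=H^{-1}(T_\ell)=H^{i-1}(M_\ell)(n)$. Let $x:\one\to T$
be a class and $E_x=\fib(x)$. Because $i\neq 2n$, the map $\Ql\to H^0(T_\ell)$
induced by $x$ is zero, see \cite[\S 1]{Sc2}. We obtain an extension of Galois
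representations
\begin{equation}\label{eq:ext}
 0\to V_\ell\to H^0((E_x)_\ell)\to\Ql\to0.
\end{equation}
Its class is the \emph{regulator} $\reg_\ell(x)$. Over $K$, the finite part of
Bloch and Kato is
\[
 H^1_f(K,V_\ell)=
 \begin{cases}
 \ker\bigl(H^1(K,V_\ell)\to H^1(I_K,V_\ell)\bigr)&\ell\neq p,\\
 \ker\bigl(H^1(K,V_p)\to H^1(K,B_{\cris}\otimes V_p)\bigr)&\ell=p.
 \end{cases}
\]
The regulator induces a $\Ql$-linear map
\[
 \rho_\ell:\HM^i(M,n)\otimes\Ql\to H^1(K,V_\ell)/H^1_f(K,V_\ell).
\]

\begin{conj}\label{conj}
Let $M$ be a Chow motive over $K$. Then for every prime $\ell$
\[
 \ker\rho_\ell=\HO^i(M,n)\otimes\Ql.
\]
\end{conj}

By (I3) this implies both parts of \cite[Conjecture 1.2]{Sc2}. It is slightly
stronger, because it allows $\Ql$-linear combinations of classes.

\begin{lemma}\label{lem:extension}
Let $L/K$ be finite. If Conjecture \ref{conj} holds for $(M_L,i,n)$, then it holds
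for $(M,i,n)$.
\end{lemma}
\begin{proof}
With rational coefficients, restriction to an open subgroup is injective on
cohomology. Hence $H^1_f(K,V_\ell)$ is the preimage of $H^1_f(L,V_\ell)$. The
corresponding statement for integral classes is (I2).
\end{proof}

\section{The specialization map}\label{sec:sp}

\subsection{Specialization and residue}
\begin{defn}
Let $\chi=\iota^*j_*:\DA(K)\to\DA(k)$. The \emph{specialization} of a morphism
$x:\one\to T$ in $\DA(K)$ is the composition
\[
 \spe(x):\one\to\chi\one\xrightarrow{\chi(x)}\chi T,
\]
where the first map is induced by the unit $\one\to j_*\one$.
\end{defn}

By purity there is an exact triangle $\one\to\chi\one\to\one(-1)[-1]$. Motivic
cohomology vanishes in negative weights, so
\begin{equation}\label{eq:unit}
 \Hom(\one,\chi\one)=\Q.
\end{equation}

Let $f:\Xh\to\Spec\Oh$ be a good model with generic fibre $X$, and put
$R=\iota^!f_*\one$. We apply $\iota^*$ to the localization triangle
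\begin{equation}\label{eq:loc}
 \iota_*R\to f_*\one\to j_*h(X)\to\iota_*R[1].
\end{equation}
By proper base change this gives an exact triangle in $\DA(k)$
\begin{equation}\label{eq:loc2}
 R\to h(Y)\to\chi h(X)\to R[1].
\end{equation}
For $x\in\HM^i(h(X),n)$ we define the \emph{residue}
$\res(x)\in\Hom(\one,R(n)[i+1])$ as the composition of $\spe(x)$ with the last
map of \eqref{eq:loc2}.

\begin{lemma}\label{lem:model}
In this situation the following holds.
\begin{enumerate}
\item The motive $h(Y)$ is a successive extension of the $h(Y^{(a)})[1-a]$. There
is a finite sequence $0=R_0\to R_1\to\dots\to R_s=R$ with exact triangles
\[
 R_{a-1}\to R_a\to h(Y^{(a)})(-a)[-a-1].
\]
\item A class $x$ is integral if and only if $\res(x)=0$.
\item If $x$ is integral, then $\cl_\ell(\spe(x))=0$ for every $\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Use the Mayer--Vietoris resolutions for the closed covering of $Y$ by its
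components. For $h(Y)$ the term of the $a$-fold intersections is $h(Y^{(a)})$,
placed in degree $a-1$. For $R$ it is the cohomology of $\Xh$ with supports in
these intersections, placed in degree $1-a$. By absolute purity this cohomology
is $h(Y^{(a)})(-a)[-2a]$.

(2) By adjunction, $\res$ is the connecting homomorphism in the long exact
sequence obtained by applying $\Hom(\one,-(n)[i])$ to \eqref{eq:loc}. Its kernel
is therefore the image of $K_{2n-i}(\Xh)^{(n)}_\Q$.

(3) By (2) and \eqref{eq:loc2}, the morphism $\spe(x)$ factors through a morphism
$y:\one\to h(Y)(n)[i]$. By (1), all weights of $H^i_\ell(h(Y)(n))$ are at most
$i-2n<0$. The class $\cl_\ell(y)$ is fixed by $\varphi$, so it is zero.
\end{proof}

\subsection{Motivic monodromy}
Let $\xi$ be the functor from $\DA(k)$ to rigid analytic motives over $K$ which
sends the special fibre of a smooth formal $\Oh$-scheme to its generic fibre, see
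\cite[\S 3.1]{AGV}.

\begin{defn}
A motive $M\in\DA(K)$ is \emph{unipotent} if its analytification lies in the
thick subcategory generated by the image of $\xi$.
\end{defn}

Both $\xi$ and analytification are monoidal. They commute with finite base change
and with direct images along unramified extensions. Hence the unipotent motives
form a thick tensor subcategory, they remain unipotent over finite extensions, and
unipotence can be tested over a finite unramified extension.

We consider the stable $\infty$-category of pairs $(P,N)$, with $P\in\DA(k)$ and
$N:P\to P(-1)$. A morphism of pairs is a morphism of motives together with a
homotopy making it commute with $N$. In particular,
\begin{equation}\label{eq:pairs}
 \Hom\bigl((\one,0),(P,N)\bigr)=\Hom(\one,\fib(N)).
\end{equation}
We fix a basis of $\omega_\ell(\one(-1))$, so that $N$ induces an endomorphism of
$\omega_\ell P$. The next theorem collects all that we need from rigid analytic
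geometry and from the $p$-adic comparison theorems.

\begin{theorem}[Ayoub--Gallauer--Vezzani, Binda--Gallauer--Vezzani]\label{thm:monodromy}
\leavevmode
\begin{enumerate}
\item Every $M\in\DA(K)$ becomes unipotent over a finite extension. If $X$ has a
projective strictly semistable model, then $h(X)$ is unipotent.
\item There is an exact monoidal functor $M\mapsto(\Psi M,N)$ from unipotent
motives to pairs. The operator $N$ is nilpotent, and $\Psi$ commutes with Tate
twists and with finite base change.
\item There is a natural isomorphism $\fib(N:\Psi M\to\Psi M(-1))\isom\chi M$.
\item For unipotent $M$ and every $\ell$ there are natural isomorphisms
\[
 W(H^a(M_\ell))\isom H^a_\ell(\Psi M).
\]
Under them $I_K$ acts trivially, a geometric Frobenius acts by $\varphi$, and the
monodromy operator is $N$ up to a non-zero constant.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are \cite[Theorem 1.3]{BGV}, in the form over $K$ given in
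\cite[\S 4]{BGV}; see also \cite[\S 3]{BKV}. By \cite[Theorem 2.1]{BGV}, the
functor $\fib(N)$ is the right adjoint of $\xi$. On analytifications this adjoint
is $\iota^*j_*$ by \cite[Theorem 3.8.1]{AGV}, which gives (3). For (4) with
$\ell\neq p$ see \cite[\S 11]{Ay} and \cite[\S 1.5]{BGV}. For $\ell=p$, part (4) is
the composition of three comparison isomorphisms. The module
$D_{\pst}(H^a(M_p))$ is the Hyodo--Kato realization of $M$ by \cite[\S 4]{DN}. This
agrees with the Hyodo--Kato realization of the analytification by
\cite[\S 3]{BKV}. The latter is the rigid realization of $(\Psi M,N)$ by
\cite[Theorem 1.7]{BGV}. Where these sources use contravariant realizations, we
compose with duality.

\subsection{The regulator modulo the finite part}
The next proposition holds for all motives and all primes once unipotence has been
achieved.

\begin{prop}\label{prop:key}
Let $M$ be a unipotent Chow motive over $K$ and $T=M(n)[i]$. For every $\ell$, the
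map $\rho_\ell$ has the same kernel as
\[
 \cl_\ell\circ\spe:\HM^i(M,n)\otimes\Ql\to H^0_\ell(\chi T).
\]
\end{prop}
\begin{proof}
Put $C=\omega_\ell\Psi T$, with its endomorphism $N$. By Theorem
\ref{thm:monodromy} (3) and (4) we have $H^{-1}(C)=W(V_\ell)$ and an exact
sequence
\begin{equation}\label{eq:wang}
 0\to W(V_\ell)/NW(V_\ell)\xrightarrow{\ \partial\ }H^0_\ell(\chi T)\to H^0(C).
\end{equation}
The extension \eqref{eq:ext} is potentially semistable, because its middle term
is the realization of a motive. So the $\Ql$-linear map $\nu$ of Lemma
\ref{lem:nu}, whose kernel is $H^1_f(K,V_\ell)$, is defined on the image of the
regulator. As $\partial$ is injective, it suffices to show that
\begin{equation}\label{eq:formula}
 \cl_\ell(\spe(x))=\gamma\cdot\partial\bigl(\nu(\reg_\ell(x))\bigr)
 \qquad\text{for all }x\in\HM^i(M,n),
\end{equation}
with a non-zero constant $\gamma$ independent of $x$.

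The class $x$ gives a morphism of pairs $\Psi(x):(\one,0)\to(\Psi T,N)$. By
\eqref{eq:pairs} and Theorem \ref{thm:monodromy} (3), it corresponds to a morphism
$\one\to\chi T$. By naturality this morphism is $\chi(x)\circ u$, where
$u:\one\to\chi\one$ corresponds to the identity of $(\one,0)$. Since $u\neq0$, it
follows from \eqref{eq:unit} that $\chi(x)\circ u$ is a fixed non-zero rational
multiple of $\spe(x)$.

Now apply $\omega_\ell$. As $\Lambda_\ell$ is a field, we may represent $C$ by a
complex with zero differential and $N$ by a chain map. A morphism of pairs
$(\Lambda_\ell,0)\to(C,N)$ is then given by an element $c\in\ker(N|C^0)$ and a
homotopy $b\in C^{-1}$. The corresponding element of $H^0(\fib(N))$ is the class
of $(c,b)$. For the morphism $\omega_\ell\Psi(x)$ we have $c=0$, because $x$
induces the zero map $\Ql\to H^0(T_\ell)$. Hence $\cl_\ell(\spe(x))$ is a fixed
non-zero multiple of $\partial(b)$.

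The fibre of the morphism of pairs $(0,b)$ is the complex
$C[-1]\oplus\Lambda_\ell e$, with $e$ in degree $0$. Its operator is $N$ on
$C[-1]$ and sends $e$ to $\pm b$, with a sign depending only on conventions. By
exactness this fibre is $\omega_\ell\Psi(E_x)$. Theorem \ref{thm:monodromy} (4)
therefore identifies the image of \eqref{eq:ext} under $W$ with
\[
 0\to H^{-1}(C)\to H^{-1}(C)\oplus\Lambda_\ell e\to\Lambda_\ell\to0.
\]
So $\nu(\reg_\ell(x))$ is a fixed non-zero multiple of the class of $b$. This
proves \eqref{eq:formula}.
\end{proof}

\begin{rem}
For $\ell\neq p$ no rigid geometry is needed here. The $\ell$-adic realization
commutes with $\iota^*j_*$, so $H^0_\ell(\chi T)=H^0(I_K,T_\ell)$, and
$\cl_\ell(\spe(x))$ is the restriction of the class of $x$ to $I_K$. Compare
\cite[\S\S 3--4]{Sc2}.
\end{rem}

\section{Abelian reduction}\label{sec:ab}

\subsection{Motives over the residue field}
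\begin{theorem}[Semisimplicity]\label{thm:ss}
\leavevmode
\begin{enumerate}
\item Every morphism in $\DAab(k)$ is the direct sum of an isomorphism and a zero
morphism.
\item Every object of $\DAab(k)$ is detected.
\item For $P\in\DAab(k)$ and $a\in\Z$, the operator $\varphi$ on $H^a_\ell(P)$ is
semisimple, and its trace is a rational number independent of $\ell$.
\end{enumerate}
\end{theorem}
This follows from the Tate conjecture for abelian varieties by an argument of
Kahn \cite{Ka}. We give the details in Section \ref{sec:proof}.

\subsection{Definition and examples}
\begin{defn}
A motive $M\in\DA(K)$ has \emph{abelian reduction} if there is a finite extension
$L/K$, with residue field $k_L$, such that $M_L$ is unipotent and
$\Psi(M_L)\in\DAab(k_L)$.
\end{defn}

The functor $\Psi$ commutes with base change, and abelian type can be tested over
finite extensions. So the last condition then holds for every $L$ over which $M$
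is unipotent. Since $\Psi$ is exact and monoidal, the motives with abelian
reduction form a thick subcategory of $\DA(K)$, stable under tensor products and
Tate twists.

\begin{lemma}\label{lem:chi-psi}
Let $M$ be unipotent. Then $\Psi M$ is of abelian type if and only if $\chi M$ is.
\end{lemma}
\begin{proof}
One direction is clear from $\chi M=\fib(N)$. Suppose that $\chi M$ is of abelian
type. By the octahedral axiom, $\fib(N^m)$ is a successive extension of the
motives $\chi M(-r)$ with $0\leq r<m$, so it is of abelian type. For large $m$ we
have $N^m=0$, and then $\Psi M$ is a direct summand of $\fib(N^m)$.
\end{proof}

\begin{prop}\label{prop:examples}
The following motives have abelian reduction:
\begin{enumerate}
\item all objects of $\DAab(K)$;
\item the motive $h(X)$, if $X$ has a projective strictly semistable model such
that all $h(Y^{(a)})$ are of abelian type.
\end{enumerate}
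\end{prop}
\begin{proof}
Suppose that $h(X)$ is unipotent and that $X$ has a good model with all
$h(Y^{(a)})$ of abelian type. Then $\chi h(X)$ is of abelian type by
\eqref{eq:loc2} and Lemma \ref{lem:model} (1). By Lemma \ref{lem:chi-psi}, the
motive $h(X)$ has abelian reduction. Together with Theorem \ref{thm:monodromy} (1)
this proves (2).

Let $X$ be a smooth projective curve, and extend $K$ so that $h(X)$ is unipotent.
By resolution of singularities for arithmetic surfaces, $X$ has a good model. Its
strata are curves and points, so $h(X)$ has abelian reduction. The motives of
curves generate $\DAab(K)$ under tensor products, twists, shifts, cones and
direct summands. This gives (1).
\end{proof}

\begin{ex}
In (2) the motive $h(X)$ itself is not required to be of abelian type. The
statement applies to every hypersurface over $\Oh$ whose reduction is a Fermat
hypersurface of degree prime to $p$, by the inductive structure of \cite{SK}. It
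also applies to quotients of Drinfeld's upper half space by sufficiently small
cocompact lattices, whose strata have Tate motives; see the description in
\cite{It}.
\end{ex}

\section{The comparison theorem}\label{sec:main}

\subsection{The main result}
We keep the notation of Section \ref{sec:conj}. In particular $i<2n$.

\begin{theorem}[Local comparison]\label{thm:local}
Let $M$ be a Chow motive over $K$. Assume that one of the following holds:
\begin{enumerate}
\item $M$ has abelian reduction, for example $M$ is of abelian type;
\item $n\leq2$.
\end{enumerate}
Then for every prime $\ell$, including $\ell=p$, the sequence
\[
 0\to\HO^i(M,n)\otimes\Ql\to\HM^i(M,n)\otimes\Ql
 \xrightarrow{\ \rho_\ell\ }\frac{H^1(K,V_\ell)}{H^1_f(K,V_\ell)}
\]
is exact.
\end{theorem}

\begin{theorem}[Global comparison]\label{thm:global}
Let $M$ be a Chow motive over a number field $F$. Assume that $M$ is of abelian
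type or that $n\leq2$.
\begin{enumerate}
\item For every prime $\ell$, the preimage of the Bloch--Kato Selmer group
$H^1_f(F,V_\ell)$ under
\[
 \reg_\ell:\HM^i(M,n)\otimes\Ql\to H^1(F,V_\ell)
\]
is $\HO^i(M,n)\otimes\Ql$.
\item For every finite place $v$, the kernel of
\[
 \HM^i(M,n)\to H^1(F_v,V_\ell)/H^1_f(F_v,V_\ell)
\]
is the same for all primes $\ell$, including the prime below $v$.
\end{enumerate}
\end{theorem}

The second assertion concerns the mixed motives $E_x$. It extends to mixed motives
of any length.

\begin{theorem}[Independence of $\ell$]\label{thm:WD}
Let $M\in\DA(K)$ have abelian reduction, and let $a\in\Z$. Then the Weil--Deligne
representations $W(H^a(M_\ell))$ are Frobenius semisimple. The isomorphism class of
\[
 W(H^a(M_\ell))\otimes_{\Lambda_\ell,\tau}\C
\]
depends neither on the prime $\ell$, which may be $p$, nor on the embedding
$\tau:\Lambda_\ell\to\C$.
\end{theorem}

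\begin{rem}
The two cases of Theorem \ref{thm:local} are deduced from the same criterion. In
the first case the realizations detect the whole specialization. In the second
they are only shown to detect the residue, which is enough.
\end{rem}

\subsection{Proof for abelian reduction}
\begin{prop}\label{prop:criterion}
Let $M$ be unipotent and a direct summand of $h(X)$, where $X$ is the generic
fibre of a good model. If $\chi M(n)[i]$ or $R(n)[i+1]$ is detected, then
Conjecture \ref{conj} holds for $(M,i,n)$.
\end{prop}
\begin{proof}
The motive $\chi M$ is a direct summand of $\chi h(X)$. By (I1) and Lemma
\ref{lem:model} (2), the space $\HO^i(M,n)$ is the kernel of $\res$ on
$\HM^i(M,n)$. It is contained in $\ker\rho_\ell$ by Lemma \ref{lem:model} (3) and
Proposition \ref{prop:key}.

We extend $\spe$ and $\res$ by $\Ql$-linearity. Let $x\in\ker\rho_\ell$. Then
$\cl_\ell(\spe(x))=0$ by Proposition \ref{prop:key}, and hence also
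$\cl_\ell(\res(x))=0$. Under the first hypothesis we get $\spe(x)=0$, and under
the second $\res(x)=0$. In both cases $x$ lies in the kernel of $\res$, which is
$\HO^i(M,n)\otimes\Ql$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local} (1)]
By Lemma \ref{lem:extension} we may assume that $M$ is unipotent and that $\Psi M$
is of abelian type. Then $\chi M(n)[i]$ is of abelian type by Lemma
\ref{lem:chi-psi}, so it is detected by Theorem \ref{thm:ss}. Choose a good model
with $M$ a direct summand of $h(X)$ and apply Proposition \ref{prop:criterion}.
\end{proof}

\subsection{Proof in weights at most two}
\begin{prop}\label{prop:two}
For every good model, every $n\leq2$ and every $m\in\Z$, the motive $R(n)[m]$ is
detected.
\end{prop}
\begin{proof}
For $P\in\DA(k)$ put $A^m(P)=\Hom(\one,P(n)[m])\otimes\Lambda_\ell$. Let $B^m(P)$
be the generalized eigenspace of $\varphi$ on $H^m_\ell(P(n))$ for the eigenvalue
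$1$. Both $A^*$ and $B^*$ send exact triangles to long exact sequences, and
$\cl_\ell$ is a natural transformation $A^*\to B^*$.

Let $Q_a=h(Y^{(a)})(-a)[-a-1]$ be the graded pieces of $R$ from Lemma
\ref{lem:model}. We claim that
\begin{equation}\label{eq:vanish}
 A^m(Q_a)=B^m(Q_a)=0\quad\text{unless $a\leq n$ and $m=2n-a+1$}.
\end{equation}
Indeed,
\[
 A^m(Q_a)=\HM^{m-a-1}(h(Y^{(a)}),n-a)\otimes\Lambda_\ell,
\]
and $n-a\leq1$. Motivic cohomology vanishes in negative weights, and in weight $0$
it is concentrated in degree $0$. In weight $1$ it consists of the units in degree
$1$ and the Picard group in degree $2$. The units of a smooth projective scheme
over $k$ are torsion. This proves \eqref{eq:vanish} for $A$. By purity, $B^m(Q_a)$
can be non-zero only if $m-a-1=2(n-a)$, and this degree has to be non-negative.
This proves \eqref{eq:vanish} for $B$.

It follows that $A^m(R)=0$ for $m\neq2n-1,2n$, and that we have a commutative
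diagram with exact rows
\[
\begin{CD}
0\to A^{2n-1}(R)@>>>A^{2n-1}(Q_2)@>>>A^{2n}(Q_1)@>>>A^{2n}(R)\to0\\
@VVV@VV\alpha V@VV\beta V@VVV\\
0\to B^{2n-1}(R)@>>>B^{2n-1}(Q_2)@>>>B^{2n}(Q_1)@>>>B^{2n}(R)\to0.
\end{CD}
\]
The map $\alpha$ is bijective. For $n<2$ both sides vanish, and for $n=2$ both
have the connected components of $Y^{(2)}$ as a basis. For the same reason $\beta$
is bijective if $n<2$. For $n=2$ it is the cycle class map on
$\Pic(Y^{(1)})\otimes\Lambda_\ell$. Over a finite field a numerically trivial line
bundle has finite order. So intersection numbers with curves separate the elements
of $\Pic(Y^{(1)})\otimes\Lambda_\ell$, and $\beta$ is injective. A diagram chase
now shows that the two outer vertical maps are injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local} (2)]
By Lemma \ref{lem:extension} and Theorem \ref{thm:monodromy} (1) we may assume
that $M$ is unipotent. Choose a good model with $M$ a direct summand of $h(X)$,
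and combine Propositions \ref{prop:criterion} and \ref{prop:two}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
By Proposition \ref{prop:examples}, Theorem \ref{thm:local} applies to $M_{F_v}$
for every finite place $v$. So the kernel in (2) consists of the classes which are
integral over $F_v$, and does not depend on $\ell$. By (I3) the map
\[
 \HM^i(M,n)/\HO^i(M,n)\to\bigoplus_v\HM^i(M_{F_v},n)/\HO^i(M_{F_v},n)
\]
is injective. After tensoring with $\Ql$, the summand at $v$ injects into
$H^1(F_v,V_\ell)/H^1_f(F_v,V_\ell)$. This proves (1).
\end{proof}

\subsection{Proof for mixed motives}
\begin{proof}[Proof of Theorem \ref{thm:WD}]
Write $D_\ell=W(H^a(M_\ell))$. Assume first that $M$ is unipotent, so that $\Psi M$
is of abelian type. Fix $m\geq1$. By Theorem \ref{thm:ss} (1) we can write
$\Psi M=P'\oplus P''$, where $N^m$ is zero on $P'$ and a split monomorphism on
$P''$. By Theorem \ref{thm:monodromy} (4),
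\[
 \ker(N^m|D_\ell)=H^a_\ell(P')
\]
for every $\ell$. By Theorem \ref{thm:ss} (3), every geometric Frobenius element
acts semisimply on this space, with a rational trace independent of $\ell$. For
large $m$ the space is all of $D_\ell$. Frobenius semisimplicity can be tested
over a finite extension, so we have proved it for all $M$ with abelian reduction.

Now let $M$ be arbitrary with abelian reduction, and let $L/K$ be a finite Galois
extension over which it is unipotent. Let $w\in W_K$ induce a positive power of
the geometric Frobenius on $\bar k$. The closed subgroup of $\Gal(L^{\nr}/K)$
generated by $w$ is open and meets the inertia subgroup trivially. Its fixed field
$K_w$ is therefore finite over $K$, the extension $LK_w/K_w$ is unramified, and
$w$ is a geometric Frobenius element of $K_w$. Hence $M$ is unipotent over $K_w$.
By the first step, the trace of $w$ on $\ker(N^m|D_\ell)$ is rational and
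independent of $\ell$, for every $m$.

These traces determine $D_\ell\otimes_\tau\C$. Indeed, let $w\in W_K$ be arbitrary
and let $w_0$ be a geometric Frobenius element. The trace of $ww_0^r$ on
$\ker N^m$ is a linear combination of exponential functions of $r$, so its values
for large $r$ determine its value at $r=0$. Thus we know the character of the
semisimple $W_K$-representation $\ker N^m$ for every $m$. A Frobenius semisimple
Weil--Deligne representation over $\C$ is a sum of representations
$\sigma\otimes\mathrm{Sp}(m)$ with $\sigma$ irreducible, and their multiplicities
can be read off from the representations $\ker N^m/\ker N^{m-1}$.
\end{proof}

\section{Comparison with earlier results}\label{sec:comparison}

\subsection{Consequences}
By Theorem \ref{thm:global}, the conjectures of Beilinson and of Bloch and Kato
for a motive of abelian type refer to the same subspace of motivic cohomology.
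The theorem also gives integrality without the construction of any model.

\begin{cor}
Let $A/F$ be an abelian variety with potentially good reduction everywhere, for
example one with complex multiplication. Then every element of $K_m(A)_\Q$ with
$m\geq2$ is integral.
\end{cor}
\begin{proof}
Let $m=2n-i$. Fix a finite place $v$, with inertia group $I$, and a prime $\ell$
not divisible by $v$. The quotient $H^1(F_v,V_\ell)/H^1_f(F_v,V_\ell)$ is the space
of Frobenius invariants in $(V_\ell)_I(-1)$. This module is pure of weight
$1-m\neq0$, so the quotient vanishes. Apply Theorem \ref{thm:local} and (I3).
\end{proof}

For arbitrary motives we obtain a conditional statement.

\begin{cor}\label{cor:conditional}
Assume that for all smooth projective varieties $Z$ over finite fields, rational
and numerical equivalence agree with rational coefficients and $K_m(Z)_\Q=0$ for
$m>0$. Then Conjecture \ref{conj} holds for all Chow motives.
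\end{cor}
\begin{proof}
By \cite{dJ}, the motives $h(Z)(r)[2r]$ generate $\DA(k)$ as a thick subcategory.
The assumption says that Proposition \ref{prop:BP} below holds for all of them.
The proof of Theorem \ref{thm:ss} (1) and (2) then shows that every object of
$\DA(k)$ is detected. We conclude by Lemma \ref{lem:extension} and Proposition
\ref{prop:criterion}.
\end{proof}

The preprint \cite{Su} claims the conjectures of Tate and Parshin for all smooth
projective varieties over finite fields. We have not verified it and do not use it.

\subsection{Special cases}
We indicate which cases were known, or within reach of earlier methods.
\begin{enumerate}
\item For $M=\one$ and $i=n=1$, the specialization is the valuation on
$K^\times\otimes\Q$. Theorem \ref{thm:local} is then the description of
$H^1_f(K,\Ql(1))$ by the units, see \cite[\S 3]{BK}.
\item For a submotive of a product of $d$ curves, $n\geq d$ and $\ell\neq p$, the
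comparison is Scholl's theorem \cite[Theorem 1.1]{Sc2}. The restriction on $n$
comes from Soul\'e's results \cite{So} over finite fields. For $\ell\neq p$ it can
also be removed by inserting Theorem \ref{thm:tate} and the results of \cite{Ka}
into Scholl's proof. That proof uses \'etale cohomology of the special fibre and
does not apply to $\ell=p$.
\item Jannsen's unpublished criterion, recorded in \cite[\S 2]{Sc2}, is the model
for the second alternative in Proposition \ref{prop:criterion}. It assumes
$\ell\neq p$ and the local invariant cycle theorem. Corollary
\ref{cor:conditional} makes neither assumption. For $\ell\neq p$, the weight
argument in Lemma \ref{lem:model} (3) is also found in \cite[\S 2]{Sc2}.
\item Let $\ell=p$. For good reduction, Nizio{\l} \cite{Ni} showed that classes
coming from the smooth model are finite. For $(i,n)=(3,2)$ and good reduction, the
relation between $\rho_p$ and the residue goes back to Langer and Saito \cite{LS}.
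For arbitrary reduction, Nekov\'a\v{r} and Nizio{\l} \cite{NN} proved that the
regulator takes values in the larger group $H^1_g$.
\item For products of elliptic curves only curves of genus at most one occur in
Sections \ref{sec:ab} and \ref{sec:proof}. In this case Spiess's theorem \cite{Sp}
can replace Theorem \ref{thm:tate}, so our results do not depend on \cite{OAI}.
\end{enumerate}

\section{Proof of the semisimplicity theorem}\label{sec:proof}

\subsection{Eigenspaces of Frobenius}
The following theorem combines \cite{Mi1} and \cite{OAI}, see
\cite[Theorem 3.1]{Mi2}.

\begin{theorem}[Tate conjecture]\label{thm:tate}
Let $A$ be an abelian variety over a finite field $k$, and let $\ell\neq p$. For
every $r$, the Galois invariants in $H^{2r}(A_{\bar k},\Ql(r))$ are spanned by the
classes of algebraic cycles.
\end{theorem}

Let $\Ph\subset\DAab(k)$ be the category of direct summands of finite sums of
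motives $h(Z)(r)[2r]$, with $Z$ a product of smooth projective curves. It is stable
under tensor products and duals, and its morphisms are correspondences modulo
rational equivalence. Over a finite extension of $k$, each of its objects is a
direct summand of a sum of twisted motives of products of Jacobians. Hence for
$P\in\Ph$ and $\ell\neq p$ the operator $\varphi$ on $H^*_\ell(P)$ is semisimple.
By Theorem \ref{thm:tate} and a trace argument, its invariants in $H^0_\ell(P)$
form the image of $\cl_\ell$.

The argument for the next proposition is due to Soul\'e \cite{So}, Geisser
\cite{Ge} and Kahn \cite{Ka}.

\begin{prop}\label{prop:BP}
Let $P_1,P_2\in\Ph$. Then $\Hom(P_1,P_2[m])=0$ for $m\neq0$, and no non-zero
morphism $P_1\to P_2$ is numerically trivial.
\end{prop}
\begin{proof}
The maps $q^{-r}\mathrm{Fr}_Z^*$ on $h(Z)(r)[2r]$ commute with all
correspondences. They define a central element $\Phi\in\End(P)$ for each
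$P\in\Ph$, which induces $\varphi$ in every realization. On $K$-theory,
$\mathrm{Fr}_Z^*$ is the Adams operator $\psi^q$. Therefore $\Phi$ acts as the
identity on $\Hom(\one,P[m])$ for all $m$. See \cite{So} for these facts.

The objects of $\Ph$ are finite dimensional in the sense of Kimura \cite{Ki}. So
the ideal of numerically trivial elements of $\End(P)$ is nilpotent
\cite[\S 9]{AK}. The quotient by this ideal is a finite dimensional semisimple
$\Q$-algebra by \cite{Ja}. Lifting idempotents, we write each object of $\Ph$ as a
finite sum of objects for which this quotient is a division algebra.

Let $P$ be such a summand. It is indecomposable, and there is a monic irreducible
$\mu\in\Q[t]$ such that $\mu(\Phi)$ is nilpotent on $P$. If $\mu\neq t-1$, then
$\Phi-1$ is invertible on $P$, and hence $\Hom(\one,P[m])=0$ for all $m$.

Suppose that $\mu=t-1$, and fix $\ell\neq p$. The space $H^*_\ell(P)$ is non-zero,
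since otherwise the identity of $P$ would be numerically trivial. It is
concentrated in degree $0$ by purity, and $\varphi$ acts trivially on it by
semisimplicity. So $H^0_\ell(P)$ and its dual $H^0_\ell(P^\vee)$ are spanned by
algebraic classes. Hence there are morphisms $\one\to P\to\one$ with non-zero
composition. As $P$ is indecomposable, $P\isom\one$.

We have shown that every object of $\Ph$ has the form $\one^r\oplus P'$ with
$\Hom(\one,P'[m])=0$ for all $m$. Apply this to $P_1^\vee\otimes P_2$. The first
assertion follows because $\Hom(\one,\one[m])=0$ for $m\neq0$. The second follows
because every non-zero morphism $\one\to\one^r\oplus P'$ has a retraction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ss}}
By Proposition \ref{prop:BP}, the category $\Ph$ is a full subcategory of the
category of numerical motives, closed under direct summands. By \cite{Ja} it is
semisimple abelian.

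Consider the finite sums $\bigoplus_mP_m[m]$ with $P_m\in\Ph$. By Proposition
\ref{prop:BP}, a morphism between two such sums is a direct sum of shifts of
morphisms in $\Ph$. It is therefore the sum of an isomorphism and a zero morphism.
In particular, cones of such morphisms and images of idempotents are again sums of
this form. These sums thus form a thick subcategory containing the generators, so
they exhaust $\DAab(k)$. This proves (1).

Let $x_1,\dots,x_r:\one\to P$ be linearly independent over $\Q$. A non-zero direct
summand of $\one^r$ is a sum of copies of $\one$, so the morphism
$(x_1,\dots,x_r):\one^r\to P$ vanishes on no such summand. By (1) it is a split
monomorphism, and so is each of its realizations. This proves (2).

For (3) we may assume that $P$ is a simple object of $\Ph$. Then $\End(P)$ is a
division algebra, so $\mu(\Phi)=0$ for an irreducible $\mu\in\Q[t]$. Hence
$\varphi$ is semisimple in every realization. By purity the roots of $\mu$ have
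absolute value $q^{a/2}$ for a single integer $a$, and $H^*_\ell(P)$ is
concentrated in this degree $a$ for every $\ell$. Since $\omega_\ell$ is symmetric
monoidal, the trace of $\varphi$ on $H^a_\ell(P)$ is $(-1)^a$ times the categorical
trace of $\Phi$. The latter lies in $\End(\one)=\Q$ and does not involve $\ell$.
\qed

\appendix
\section{The finite part and the monodromy operator}
\setcounter{defn}{0}
\renewcommand{\thedefn}{A.\arabic{defn}}

The following lemma is standard. We include it in a form which covers all primes
at once. Let $V$ be a potentially semistable $\ell$-adic representation of $G_K$.
Let $H^1_{\pst}(K,V)\subset H^1(K,V)$ be the subspace of classes of extensions
\[
 0\to V\to E\to\Ql\to0
\]
with $E$ potentially semistable. For such an extension choose a lift $e\in W(E)$ of
$1\in W(\Ql)=\Lambda_\ell$. Then $Ne\in W(V)$, and its class modulo $NW(V)$ does not
depend on $e$. We call this class $\nu(E)$.

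\begin{lemma}\label{lem:nu}
The map $\nu:H^1_{\pst}(K,V)\to W(V)/NW(V)$ is $\Ql$-linear, and its kernel is
$H^1_f(K,V)$.
\end{lemma}
\begin{proof}
The target is $\Ext^1_{\Lambda_\ell[N]}(\Lambda_\ell,W(V))$, and $\nu$ is the map
on extensions induced by the exact $\Ql$-linear functor $W$. So $\nu$ is linear.
Moreover, $\nu(E)=0$ if and only if
\begin{equation}\label{eq:surj}
 W(E)^{N=0}\to\Lambda_\ell
\end{equation}
is surjective.

Let $\ell\neq p$. The class of $E$ is finite if and only if $E^{I_K}\to\Ql$ is
surjective. We have $E^{I_K}=(W(E)^{N=0})^{I_K}$, where $I_K$ acts on $W(E)$
through a finite quotient. Taking invariants under a finite group is exact, so the
condition is equivalent to the surjectivity of \eqref{eq:surj}.

Let $\ell=p$. The class of $E$ is finite if and only if
$D_{\cris}(E)\to D_{\cris}(\Q_p)$ is surjective. In this case the extension splits
after tensoring with $B_{\cris}$, so $E$ is potentially semistable. For such $E$ we
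have $D_{\cris}(E)=(D_{\pst}(E)^{N=0})^{G_K}$, for the semilinear action of $G_K$.
This action has open stabilizers, so taking invariants is again exact. The
condition is therefore equivalent to the surjectivity of \eqref{eq:surj}.
\end{proof}

\end{document}
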